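\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{itheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathcal{S}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ent}{\mathrm{ent}}

\title{Floer cohomology and quasimorphisms\\ on symplectic mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $M^{2n}$, $n \geq 2$, be a Liouville domain, and $\Gamma$ the group of isotopy classes of symplectic automorphisms of $M$ which are the identity near $\partial M$. A Lagrangian sphere $L \subset M$, with any framing, determines a Dehn twist $\tau_L \in \Gamma$. Write $h(L,L')$ for the dimension of the ungraded Floer cohomology $HF(L,L';\Z/2)$. We say that two spheres \emph{cross} if $h(L,L')>0$ and they are not isomorphic in the Fukaya category; the second condition is automatic unless $h(L,L') = 2$.

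A function $\phi: \Gamma \to \R$ is a \emph{homogeneous quasimorphism} if $\phi(g^k) = k\phi(g)$ for all $g,k$, and its defect $D(\phi) = \sup |\phi(gg')-\phi(g)-\phi(g')|$ is finite. We use Seidel's long exact sequence \cite{seidel03} to construct such functions. Those of the first kind detect a Dehn twist.

\begin{itheorem} \label{th:one}
Suppose that $n$ is even, and set $b = \dim H_n(M;\Z/3)$. If $L$ crosses some Lagrangian sphere, there is a homogeneous quasimorphism $\phi$ on $\Gamma$ with $\phi(\tau_L) \geq 1/17$ and $D(\phi) \leq 18 \cdot 3^b$. In particular $\tau_L$ has positive stable commutator length: if $\tau_L^k$ is a product of $s$ commutators in $\Gamma$, then
\[
k \leq 612 \cdot 3^b\, s.
\]
\end{itheorem}

Those of the second kind vanish on all twists. They are controlled by the growth rate
\[
\ent(g) = \sup_{X,Y}\; \limsup_{N \to \infty} \tfrac1N \log_2\big(1+h(X,g^NY)\big) \in [0,\infty],
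\]
where $X,Y$ run over Lagrangian spheres. This is zero for a Dehn twist.

\begin{itheorem} \label{th:two}
Suppose that $M$ contains Lagrangian spheres $A,B$ which cross; if $n$ is odd, assume that their intersection number $A \cdot B$ is nonzero. Then $\Gamma$ carries infinitely many homogeneous quasimorphisms which are linearly independent modulo homomorphisms, and which satisfy $|\phi(g)| \leq C\, \ent(g)$ for a constant $C$. In particular, the bounded cohomology $H^2_b(\Gamma;\R)$ is infinite-dimensional.
\end{itheorem}

Both statements have well-known models in dimension two. Endo and Kotschick \cite{ek} proved that twists along separating curves on closed surfaces have positive stable commutator length, and Korkmaz \cite{korkmaz} treated the remaining curves; those proofs rest on the gauge theory of symplectic four-manifolds. Bestvina and Fujiwara \cite{bf} obtained infinitely many quasimorphisms from the action on the curve complex. Bestvina, Bromberg and Fujiwara \cite{bbf} later recovered positivity for twists from subsurface projections.

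Fan and Filip \cite[Introduction]{ff} ask whether the construction of \cite{bf} can be extended to the symplectic case. Smith \cite[Section 3.2]{smith} describes what would follow from conjectural nonpositive curvature of spaces of stability conditions, and asks for Floer-theoretic conditions under which a set of symplectomorphisms is bounded under a quasimorphism. Theorem \ref{th:two} answers both questions for the manifolds to which it applies, without using stability conditions. As far as we know, quasimorphisms on higher-dimensional symplectic mapping class groups were previously available only in examples where the group, or its action on a category, can be determined; see for instance \cite{wu}, \cite{ss}, and the $A_2$ computation in \cite{ff}. The quasimorphisms of \cite{ep} concern the identity component. For general $M$ one knows braid subgroups \cite{ks}, free subgroups \cite{keating}, and classes of positive Floer-theoretic entropy \cite{kk}, but a quasimorphism on a subgroup need not extend. The closest work on the technical side is that of Keating \cite{keating} and Barbacovi--Kikuta \cite{bk}, who derive rank inequalities for powers of a twist from the exact sequence. Some comments on the statements follow.

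(i) We assume nothing about $c_1(M)$, or about generation of the Fukaya category. Two spheres which meet transversally in one point satisfy all the hypotheses. Hence Theorem \ref{th:two} applies to the Milnor fibre of every isolated hypersurface singularity in at least three variables which is not Morse. The proofs work equally for any subgroup of $\Gamma$ containing $\tau_L$, respectively $\tau_A$ and $\tau_B$.

(ii) Theorem \ref{th:one} cannot be proved by counting the twists in a word. Already in dimension four, products of four and of six positive twists can be equal \cite{oba}.

(iii) The quasimorphisms of Theorem \ref{th:two} are bounded on the set of products of $k$ classes with $\ent = 0$, for each $k$. Malyutin \cite{malyutin} proved that a subset of a countable group on which three linearly independent homogeneous quasimorphisms are bounded is transient for every nondegenerate random walk. Thus such a walk on $\Gamma$ almost surely visits the set of products of $k$ Dehn twists only finitely often, as envisaged in \cite{smith}.

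(iv) We do not prove Theorem \ref{th:one} for odd $n$, and we do not treat closed $M$. Nor do we know whether $3^b$ can be replaced by a linear function of $b$, as the case of surfaces suggests.

The two ingredients are developed separately. The first chapter extracts from the exact sequence a number which measures how much two spheres twist around a third, in analogy with the annular projections of Masur and Minsky \cite{mm}. The second is combinatorial, and turns such numbers into quasimorphisms. The theorems are proved in the third, which ends with a version of Theorem \ref{th:one} for derived categories.

\numberwithin{equation}{section}

\section{Twisting around a sphere}

The exact sequence expresses the change of $h$ under one twist through the rank of a product map. We exploit the fact that these maps can be composed. A useful picture is that of sheaves on an elliptic curve, where the twist along a point $p$ is $\otimes\, \mathcal{O}(p)$, and the product map extracts the leading term of a homomorphism at $p$; compare \cite{pol}. The twisting number then plays the role of a difference of slopes.

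\subsection{Input from Floer theory}

We work in the triangulated envelope of the ungraded Fukaya category of $M$ over $\Z/2$, and write $H(X,Y)$ for its morphism spaces. Since $n \geq 2$, Lagrangian spheres are exact, and so are their isotopies. Let $\Sph$ be the set of isomorphism classes of Lagrangian spheres; from now on we call its elements \emph{spheres}. Two spheres \emph{meet} if $h>0$, which means that they are equal or cross. We need four facts.

\begin{itemize}
\item[(F1)] For a sphere $X$, the algebra $H(X,X)$ has a basis $1,\epsilon$ with $\epsilon^2 = 0$. It has a linear form $\mathrm{tr}$ such that $(a,a') \mapsto \mathrm{tr}(aa')$ is a perfect pairing between the finite-dimensional spaces $H(Y,X)$ and $H(X,Y)$, for every sphere $Y$. In particular $h$ is symmetric.

\item[(F2)] Write $T_S$ for the action of $\tau_S$ on $\Sph$. For spheres $S,X$ there is an exact triangle whose first map is evaluation,
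\begin{equation} \label{eq:triangle}
H(S,X) \otimes S \longrightarrow X \longrightarrow T_SX.
\end{equation}

\item[(F3)] $\Gamma$ acts on $\Sph$ preserving $h$. One has $gT_S = T_{gS}\,g$ and $T_SS = S$.

\item[(F4)] If $h(S,X) = 1$, the numbers $h(X,T_S^jX)$, $j \in \Z$, are unbounded.
\end{itemize}

(F1) is Poincar\'e duality \cite[Section 12]{seidel08}, and (F3) is naturality. (F2) is the exact sequence of \cite{seidel03} in the categorical form \cite[Corollary 17.17]{seidel08}; the ungraded version is the one used in \cite{keating}. It implies that $T_SX = X$ if $h(S,X) = 0$.

For (F4) we use the following results from \cite[Section 2 and Proposition 6.4]{keating}. The $A_\infty$-algebra $CF(S,S)$ is quasi-isomorphic to $\Lambda = (\Z/2)[\epsilon]/\epsilon^2$. For $j>0$, the sum $h(X,T_S^jX) + h(X,X)$ is at least the dimension of the cohomology of the reduced bar complex
\[
\textstyle\bigoplus_{0 \leq i < j} H(S,X) \otimes \epsilon^{\otimes i} \otimes H(X,S),
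\]
where the outer factors are minimal $A_\infty$-modules over $\Lambda$. On a one-dimensional minimal module, the operation with $d$ inputs equal to $\epsilon$ is a scalar $c_d$. The $A_\infty$-relations say that $(\sum_d c_dt^d)^2 = 0$, so all $c_d$ vanish. Hence the bar complex has zero differential, and $h(X,T_S^jX) \geq j-2$.

\begin{lemma} \label{th:epsilon}
If $X \neq S$ are spheres, $\epsilon \in H(X,X)$ acts as zero on $H(S,X)$.
\end{lemma}

\begin{proof}
Suppose that $\epsilon a \neq 0$. By (F1) there is an $a' \in H(X,S)$ with $\epsilon aa' \neq 0$. Then $aa'$ is invertible. Therefore $a'a \in H(S,S)$ is not nilpotent, hence also invertible, and $a$ is an isomorphism.
\end{proof}

\subsection{The rank of the product}

Fix a sphere $S$, and write $T = T_S$ and $V_X = H(S,X)$. All other spheres in this section are assumed to cross $S$. This class of spheres is preserved by $T$, and so is $\dim V_X > 0$. Let
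\[
R(X,Y) \subset \Hom(V_X,V_Y)
\]
be the space of linear maps given by composition with an element of $H(X,Y)$. Call it \emph{full} if equality holds. Applying $H(-,Y)$ to \eqref{eq:triangle} gives an exact triangle of vector spaces $H(TX,Y) \to H(X,Y) \to \Hom(V_X,V_Y)$, in which the second map has image $R(X,Y)$. Thus
\begin{equation} \label{eq:rank}
2\dim R(X,Y) = h(S,X)h(S,Y) + h(X,Y) - h(TX,Y).
\end{equation}
The right hand side is unchanged if one applies $T$ to both $X$ and $Y$. Set
\[
r_j(X,Y) = \dim R(X,T^jY) = \dim R(T^iX,T^{i+j}Y), \qquad e = h(S,X)h(S,Y).
\]
By \eqref{eq:rank} and the symmetry of $h$,
\begin{align}
h(X,T^jY) - h(X,T^{j-1}Y) &= 2r_j(X,Y) - e, \label{eq:step} \\
r_j(X,Y) + r_{1-j}(Y,X) &= e. \label{eq:dual}
\end{align}
Since $h \geq 0$, it follows from \eqref{eq:step} that $r_j(X,Y)$ cannot be $0$ for all $j>0$, and cannot be $e$ for all $j<0$.

Composition maps $R(Y,U) \otimes R(X,Y)$ to $R(X,U)$. This has two consequences, by linear algebra:
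\begin{itemize}
\item[(C1)] if $R(X,Y)$ and $R(Y,U)$ are full, so is $R(X,U)$;
\item[(C2)] if $R(X',X)$ and $R(Y,Y')$ are full and $R(X,Y) \neq 0$, then $R(X',Y')$ is full.
\end{itemize}

\begin{lemma} \label{th:self}
$R(X,T^jX)$ is full for all $j \geq 2$.
\end{lemma}

\begin{proof}
Write $a = \dim V_X$ and $r_j = r_j(X,X)$. By Lemma \ref{th:epsilon}, $R(X,X)$ consists of the multiples of the identity. Hence $r_0 = 1$, and $r_1 = a^2-1$ by \eqref{eq:dual}.

Assume first that $a \geq 2$. We claim that $r_{-j} = 0$ whenever $r_j \geq a^2-1$. Otherwise take a nonzero $F \in R(T^jX,X)$. The space $F \circ R(X,T^jX)$ lies in $R(X,X)$, and has dimension at least $a \cdot \mathrm{rank}(F) - 1 \geq 1$. It therefore contains the identity, so $F$ has rank $a$. But then its dimension is at least $a^2-1>1$, a contradiction. The claim for $j = 1$, together with \eqref{eq:dual}, gives $r_2 = a^2$. The claim for $j = 2$ then gives $r_3 = a^2$, and (C1) takes care of all larger $j$.

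Now assume that $a = 1$. The set $J = \{j : r_j = 1\}$ is closed under addition by (C1), and contains exactly one of $j$, $1-j$ for each $j$. It contains $0$ but not $1$. By the observation after \eqref{eq:dual}, it has a positive element. If it also had a negative one, it would be a subgroup of $\Z$. That subgroup would omit $-1$, hence contain $2$, hence equal $2\Z$. Then $h(X,T^jX)$ would be periodic by \eqref{eq:step}, contrary to (F4). So $J$ has no negative elements, and therefore contains all $j \geq 2$.
\end{proof}

\begin{lemma} \label{th:u}
There is a least integer $u = u(X,Y)$ such that $R(X,T^jY)$ is full for all $j \geq u$. One has $u(X,X) \leq 2$, and
\[
u(X,U) \leq u(X,Y) + u(Y,U), \qquad 2 \leq u(X,Y) + u(Y,X) \leq 6.
\]
\end{lemma}

\begin{proof}
Suppose that $r_i(X,Y) \neq 0$, and that $j \geq i+4$. Apply (C2) and Lemma \ref{th:self} to the four spheres $T^{-2}X$, $X$, $T^iY$, $T^{j-2}Y$. This shows that
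\begin{equation} \label{eq:four}
r_i(X,Y) \neq 0 \quad \Longrightarrow \quad r_j(X,Y) = e \text{ for all } j \geq i+4.
\end{equation}
Some $r_i$ is nonzero, and not all are equal to $e$, so $u$ exists. The bound on $u(X,X)$ is Lemma \ref{th:self}, and subadditivity follows from (C1). By \eqref{eq:dual}, the least $i$ with $r_i(X,Y) \neq 0$ is $i = 2-u(Y,X)$. Clearly $i \leq u(X,Y)$, and $u(X,Y) \leq i+4$ by \eqref{eq:four}.
\end{proof}

\subsection{Twisting numbers}

For spheres $X,Y$ which cross $S$, define
\[
w_S(X,Y) = \tfrac12\big(u(Y,X) - u(X,Y)\big).
\]

\begin{prop} \label{th:w}
Let $X,Y,U$ cross $S$.
\begin{itemize}
\item[(a)] $w_S$ is antisymmetric, and $|w_S(X,Y) + w_S(Y,U) - w_S(X,U)| \leq 5$.
\item[(b)] $w_{gS}(gX,gY) = w_S(X,Y)$ for $g \in \Gamma$, and $w_S(X,T_S^jY) = w_S(X,Y) + j$.
\item[(c)] $h(X,Y) \geq \big(|w_S(X,Y)| - 2\big)\, h(S,X)\, h(S,Y)$.
\item[(d)] If $L$ is a sphere with $h(L,S) = 0$, then $w_S(X,T_L^jX) \geq -1$ for all $j \geq 0$.
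\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{th:u} one can write $u(X,Y) = \sigma(X,Y) - w_S(X,Y)$, where $\sigma$ is symmetric and takes values in $[1,3]$.

(a) Subadditivity of $u$ gives $w_S(X,Y) + w_S(Y,U) - w_S(X,U) \leq 3+3-1$. The opposite bound follows by exchanging $X$ and $U$.

(b) By \eqref{eq:step}, $u$ is determined by the values of $h$, so (F3) implies invariance. By definition $u(X,TY) = u(X,Y)-1$ and $u(TY,X) = u(Y,X)+1$.

(c) Set $u = u(X,Y)$. If $u \leq 0$, summing \eqref{eq:step} over $u \leq j \leq 0$ gives $h(X,Y) \geq (1-u)e$; the same inequality is trivial if $u>0$. Now $1-u \geq w_S(X,Y)-2$, and one can exchange $X$ and $Y$.

(d) Since $T_L$ fixes $S$, it preserves the class of spheres which cross $S$. The map $Y \to T_LY$ from \eqref{eq:triangle} induces an isomorphism $V_Y \to V_{T_LY}$, because $H(S,L) = 0$. Hence, if $R(T^{-i}X,Y)$ is full, so is $R(T^{-i}X,T_LY)$. This proves that $u(X,T_LY) \leq u(X,Y)$. By induction $u(X,T_L^jX) \leq 2$, and the result follows from $\sigma \geq 1$.
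\end{proof}

\begin{remark}
Parts (b) and (c) imply that $h(X,T_S^jY) + h(X,Y) \geq (|j|-4)\,h(S,X)h(S,Y)$. The corresponding inequalities in \cite{keating} and \cite{bk} have a factor $2$ or $1$ in place of $|j|-4$.
\end{remark}

The next statement is an analogue of Behrstock's inequality \cite{behrstock}.

\begin{lemma} \label{th:behrstock}
If $X,S,S'$ cross pairwise, then $|w_S(X,S')| \leq 3$ or $|w_{S'}(X,S)| \leq 3$.
\end{lemma}

\begin{proof}
Otherwise, Proposition \ref{th:w}(c) gives $h(X,S') > h(X,S) > h(X,S')$.
\end{proof}

\section{Walls}

The construction in this chapter descends from the counting quasimorphisms of Brooks \cite{brooks}. The sum of all large twisting numbers is not suitable, since bounded errors can occur at arbitrarily many spheres. Instead we count longest chains of walls, a device which is familiar from the study of cube complexes and their generalizations; see \cite{psz} and the references there.

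\subsection{Counting chains}

Let $\Omega$ be a nonempty set on which $\Gamma$ acts. A \emph{wall} is a pair $W = (W^-,W^+)$ of disjoint subsets of $\Omega$, whose union need not be all of $\Omega$. Write
\[
W < W' \quad \text{if} \quad W^+ \cup W'^- = \Omega.
\]
This implies $W^- \subset W'^-$ and $W^+ \supset W'^+$, so the relation is transitive. Two walls are \emph{transverse} if all four intersections $W^{\pm} \cap W'^{\pm}$ are nonempty. A wall \emph{separates $x$ from $y$} if $x \in W^-$ and $y \in W^+$; note that the order matters. For a family $\WW$ of walls, let $c_\WW(x,y)$ be the supremum of the lengths of chains $W_1 < \dots < W_k$ in $\WW$ whose members separate $x$ from $y$.

\begin{prop} \label{th:count}
Let $\Gamma_1 \subset \Gamma$ be a subgroup of finite index $q$. Let $\WW$ be a $\Gamma_1$-invariant family of walls, no two of which are transverse, and such that $c_\WW$ is finite everywhere. Set $c = \sum_{\gamma \in \Gamma/\Gamma_1} c_{\gamma\WW}$. Then
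\begin{equation} \label{eq:fekete}
\ell(g) = \lim_{N \to \infty} \frac{c(x,g^Nx)}{N} = \inf_{N \geq 1} \frac{c(x,g^Nx)+q}{N}
\end{equation}
exists and is independent of $x \in \Omega$. The function $\phi(g) = \ell(g) - \ell(g^{-1})$ is a homogeneous quasimorphism with $D(\phi) \leq 18q$.
\end{prop}

\begin{proof}
Write $c_\WW(x|yz)$ for the greatest length of a chain which separates $x$ from both $y$ and $z$, and similarly $c_\WW(xz|y)$. We claim that
\begin{equation} \label{eq:tripod}
-2 \leq c_\WW(x,y) - c_\WW(x|yz) - c_\WW(xz|y) \leq 1.
\end{equation}
Given a chain separating $x$ from $y$, let $i$ be the last index with $z \in W_i^+$, or $0$ if there is none. Then $z \in W_j^+$ for $j \leq i$, and $z \in W_j^-$ for $j \geq i+2$. This proves the upper bound.

For the lower bound, take chains $W_1 < \dots < W_k$ and $W_1' < \dots < W_l'$ realizing $c_\WW(x|yz)$ and $c_\WW(xz|y)$. Both separate $x$ from $y$, so we may assume $k,l \geq 2$. Suppose that some $p \in \Omega$ lies outside $W_{k-1}^+ \cup W_2'^-$. Then $p \in W_k^- \cap W_1'^+$. The points $x,y,z$ lie in the other three intersections of sides of $W_k$ and $W_1'$, so these walls would be transverse. Hence $W_{k-1} < W_2'$, and one obtains a chain of length $k+l-2$. This proves \eqref{eq:tripod}.

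The same holds for each $\gamma\WW$, and $c$ is $\Gamma$-invariant. The upper bound implies $c(x,y) \leq c(x,z) + c(z,y) + q$. Therefore $c(x,g^Nx)+q$ is subadditive in $N$, and changing $x$ alters it by a bounded amount. This gives \eqref{eq:fekete}.

Adding three instances of \eqref{eq:tripod}, one sees that $c_\WW(x,y) + c_\WW(y,z) + c_\WW(z,x)$ differs by an element of $[-6,3]$ from an expression which is symmetric in $x,y,z$. Hence $\Phi(x,y) = c(x,y) - c(y,x)$ satisfies
\[
|\Phi(x,y) + \Phi(y,z) + \Phi(z,x)| \leq 9q.
\]
It follows that $g \mapsto \Phi(x,gx)$ has defect at most $9q$. Its homogenization is $\phi$, and homogenizing at most doubles the defect \cite[Lemma 2.58]{calegari}.
\end{proof}

\subsection{Markings}

Fix a $\Gamma$-invariant set of spheres $\YY \subset \Sph$. A \emph{marking} is a finite sequence $x = (X_1,\dots,X_k)$ of spheres such that each $Z \in \YY$ crosses at least one $X_i$. Let $\Omega$ be the set of markings, which we assume to be nonempty. $\Gamma$ acts on it, and inserting further spheres at the start of a marking yields another marking.

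For $Z \in \YY$, let $p_Z(x)$ be the \emph{first} term of $x$ which crosses $Z$. Whenever a marking appears as an argument of $w_Z$, it is to be replaced by this term. Parts (a) and (b) of Proposition \ref{th:w} then hold for markings. For $x = (X_i)$ and $y = (Y_j)$ set $\|x,y\| = 1 + \max_{i,j} h(X_i,Y_j)$. By part (c),
\begin{equation} \label{eq:bounded}
|w_Z(x,y)| \leq \|x,y\| + 1 \quad \text{for all } Z \in \YY.
\end{equation}

\begin{lemma} \label{th:marked}
If $Z,Z' \in \YY$ cross and $x \in \Omega$, then $|w_Z(x,Z')| \leq 3$ or $|w_{Z'}(x,Z)| \leq 3$.
\end{lemma}

\begin{proof}
If $p_Z(x) = p_{Z'}(x)$, this is Lemma \ref{th:behrstock}. Otherwise we may assume that $X = p_Z(x)$ comes before $p_{Z'}(x)$, so that it does not cross $Z'$. Then either $X = Z'$ and $w_Z(X,Z') = 0$; or $h(X,Z') = 0$, and $|w_Z(X,Z')| \leq 2$ by Proposition \ref{th:w}(c).
\end{proof}

\begin{lemma} \label{th:positive}
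Let $L$ be a sphere and $x$ a marking. There is a $C$ such that $w_Z(x,T_L^jx) \geq -C$ for all $Z \in \YY$ and $j \geq 0$. If $x$ starts with $L$, one can take $C = 1$.
\end{lemma}

\begin{proof}
Suppose that $x$ starts with $L$. If $Z$ crosses $L$, then $p_Z(x) = p_Z(T_L^jx) = L$, and the twisting number is $0$. If $Z = L$, it is $j$. If $h(Z,L) = 0$, then $p_Z(T_L^jx) = T_L^jp_Z(x)$, and Proposition \ref{th:w}(d) applies.

In general, let $x'$ be the result of inserting $L$ at the start of $x$. Since $\|T_L^jx,T_L^jx'\| = \|x,x'\|$, the claim for $x$ follows from that for $x'$, using \eqref{eq:bounded} and Proposition \ref{th:w}(a).
\end{proof}

For $Z \in \YY$ and $K \geq 12$, call $W$ a \emph{$Z$-wall of width $K$} if $w_Z(x,y) \geq K$ for all $x \in W^-$, $y \in W^+$. If no width is mentioned, it is understood to be $12$.

\begin{lemma} \label{th:nontransverse}
If $Z,Z' \in \YY$ meet, a $Z$-wall $W$ cannot be transverse to a $Z'$-wall $W'$.
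\end{lemma}

\begin{proof}
If $Z = Z'$, points $x \in W^- \cap W'^+$ and $y \in W^+ \cap W'^-$ would satisfy both $w_Z(x,y) \geq 12$ and $w_Z(y,x) \geq 12$. Suppose then that $Z,Z'$ cross. Two markings with $|w_Z(\cdot,Z')| \leq 3$ have twisting number at most $3+3+5 = 11$ around $Z$. So one side of $W$ contains no such marking. Likewise, one side of $W'$ contains no marking with $|w_{Z'}(\cdot,Z)| \leq 3$. These two sides are disjoint by Lemma \ref{th:marked}.
\end{proof}

\subsection{A height function}

To bound the length of chains, we show that Floer ranks grow exponentially along them. Fix markings $x = (X_1,\dots,X_k)$ and $y$, and set $\beta = 1+\log_2 \|x,y\|$. For $Z \in \YY$ with $w_Z(x,y) \geq 12$, let $i$ be the position of $p_Z(x)$ in $x$, and define
\[
\nu(Z) = \log_2 h(X_i,Z) + (k-i)\beta.
\]
By Proposition \ref{th:w}(c), $h(X_i,Z) \leq h(X_i,p_Z(y))$. So the first summand lies in $[0,\beta-1]$, and
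\begin{equation} \label{eq:range}
0 \leq \nu(Z) \leq k\beta - 1.
\end{equation}

\begin{lemma} \label{th:height}
Let $W<W'$ be a $Z$-wall and a $Z'$-wall, both separating $x$ from $y$. If $Z$ and $Z'$ cross, then $\nu(Z') \geq \nu(Z)+1$.
\end{lemma}

\begin{proof}
The marking $z = (Z,Z',X_1,\dots,X_k)$ has $p_Z(z) = Z'$ and $p_{Z'}(z) = Z$. It lies in $W^+$ or in $W'^-$. In the first case, $w_Z(x,Z') \geq 12$. In the second case $w_{Z'}(Z,y) \geq 12$, so $|w_Z(y,Z')| \leq 3$ by Lemma \ref{th:marked}, and $w_Z(x,Z') \geq 12-3-5$. In either case $w_Z(X_i,Z') \geq 4$, where $X_i = p_Z(x)$.

It follows that $X_i \neq Z'$, and that $h(X_i,Z') \geq 2h(X_i,Z)$ by Proposition \ref{th:w}(c). In particular $X_i$ crosses $Z'$, so the position of $p_{Z'}(x)$ is at most $i$. If it equals $i$, the first summand of $\nu$ increases by at least $1$. If it is smaller, $\nu(Z') \geq (k-i+1)\beta \geq \nu(Z)+1$.
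\end{proof}

\section{Putting the pieces together}

It remains to find families of walls to which Proposition \ref{th:count} applies. In view of Lemma \ref{th:nontransverse}, the obstacle comes from pairs of spheres with zero Floer cohomology. For surfaces, the corresponding difficulty is resolved by passing to a subgroup of finite index \cite{bbf}. Here a congruence subgroup will do.

\subsection{Congruence subgroups}

Recall that $h(X,Y) \geq |X \cdot Y|$, since the Euler characteristic of Floer cohomology is the intersection number up to sign. For even $n$, a Lagrangian sphere has self-intersection number $\pm 2$.

\begin{lemma} \label{th:congruence}
Let $A,B$ be as in Theorem \ref{th:two}. There is a normal subgroup $\Gamma_0 \subset \Gamma$ of finite index, such that every sphere in $\Gamma_0A \cup \Gamma_0B$ meets $A$ or $B$. Moreover, $\YY = \Gamma A \cup \Gamma B$ admits a marking.
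\end{lemma}

\begin{proof}
Let $p = 3$ if $n$ is even, and let $p$ be a prime not dividing $A \cdot B$ if $n$ is odd. Take $\Gamma_0$ to be the kernel of the action on the finite group $H_n(M;\Z/p)$, and let $g \in \Gamma_0$. For even $n$, the numbers $gA \cdot A$ and $gB \cdot B$ are nonzero modulo $p$. For odd $n$, the same is true of $gA \cdot B$ and $gB \cdot A$. This proves the first statement.

List the spheres $\gamma A,\gamma B$, where $\gamma$ runs over coset representatives for $\Gamma/\Gamma_0$. Each $Z \in \YY$ meets one of them. If it is equal to $\gamma A$ or $\gamma B$, it crosses the other member of that pair. So the list is a marking.
\end{proof}

We use this $\YY$, and the associated set $\Omega$, for the rest of the proof.

\subsection{One sphere}

\begin{proof}[Proof of Theorem \ref{th:one}]
Take $A = L$, and let $B$ be a sphere which crosses it. Orient $L$, and let $\Gamma_1$ be the stabilizer of $[L] \in H_n(M;\Z/3)$. Its index is $q \leq 3^b$. Any two spheres in $\Gamma_1L$ meet, since their intersection number is $\pm 2$ modulo $3$. Let $\WW$ be the family of all $Z$-walls with $Z \in \Gamma_1L$. It is $\Gamma_1$-invariant, and no two of its members are transverse, by Lemma \ref{th:nontransverse}.

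We check that $c_\WW(x,y)$ is finite. In a chain separating $x$ from $y$, choose a sphere $Z$ for each wall. By Lemma \ref{th:height} and \eqref{eq:range}, this sphere changes fewer than $k\beta$ times along the chain. So it suffices to bound a chain of $Z$-walls for a single $Z$. Let $W$ be a member of it. If $T_Z^jx \in W^-$, then $w_Z(x,y) - j \geq 12$. Since $x \in W^-$, there is a largest such $j$, and $0 \leq j \leq w_Z(x,y)-12$. The marking $T_Z^{j+1}x$ is not in $W^-$. It is not in $W^+$ either, because $w_Z(T_Z^jx,T_Z^{j+1}x) = 1$. A marking can lie outside both sides for at most one wall of a chain, so the numbers $j$ for the different walls are distinct. The length is therefore at most $w_Z(x,y) \leq \|x,y\|+1$.

Proposition \ref{th:count} now gives a homogeneous quasimorphism $\phi$ with $D(\phi) \leq 18q$. To evaluate it, take a marking $x = (L,B,\dots)$. By Lemma \ref{th:positive}, no $Z$-wall with $Z \in \YY$ separates $T_L^Nx$ from $x$, for any $N \geq 0$. Hence $\ell(\tau_L^{-1}) = 0$. On the other hand, consider
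\[
W_j^- = \{y : w_L(B,y) \leq 17j\}, \qquad W_j^+ = \{y : w_L(B,y) \geq 17(j+1)\}.
\]
These are $L$-walls by Proposition \ref{th:w}(a), and $W_j < W_{j+1}$. Since $w_L(B,T_L^Nx) = N$, the walls $W_0,\dots,W_{N-1}$ separate $x$ from $T_L^{17N}x$. Thus $\phi(\tau_L) = \ell(\tau_L) \geq 1/17$.

Finally, a homogeneous quasimorphism is bounded by $D(\phi)$ on commutators \cite[Section 2.2]{calegari}, hence by $2sD(\phi)$ on products of $s$ commutators. This gives $k/17 \leq 36qs$.
\end{proof}

\subsection{Two spheres}

For Theorem \ref{th:two} we use walls which record twisting around three successive spheres. Let $q$ be the index of the subgroup $\Gamma_0$ from Lemma \ref{th:congruence}, and let $m \geq 28$ be a multiple of $q$. Set $A_j = A$ for odd $j$, and $A_j = B$ for even $j$. Define
\[
g_0 = 1, \qquad g_j = g_{j-1}\tau_{A_j}^m, \qquad S_j = g_jA_j, \qquad f = g_2 = \tau_A^m\tau_B^m,
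\]
for all $j \in \Z$. All $g_j$ lie in $\Gamma_0$, and $fS_j = S_{j+2}$. Since $(S_j,S_{j+1}) = g_j(A_j,A_{j+1})$, consecutive spheres cross, and each sphere in $\Gamma_0A \cup \Gamma_0B$ meets $S_j$ or $S_{j+1}$. Moreover,
\[
w_{S_j}(S_{j-1},S_{j+1}) = w_{A_j}(A_{j-1},T_{A_j}^mA_{j-1}) = m.
\]
Consider
\[
P_j^- = \{x : |w_{S_j}(x,S_{j-1})| \leq 3\}, \qquad P_j^+ = \{x : |w_{S_j}(x,S_{j+1})| \leq 3\}.
\]
By Proposition \ref{th:w}(a), $P_j$ is an $S_j$-wall of width $m-16$. Lemma \ref{th:marked} says precisely that $P_j < P_{j+1}$. Therefore $W = (P_1^-,P_3^+)$ satisfies $W^{\pm} \subset P_i^{\pm}$ for $i = 1,2,3$, and is an $S_i$-wall of width $m-16$ for each of these $i$. Let $\WW_m$ be its $\Gamma_0$-orbit.

\begin{lemma} \label{th:chains}
No two walls in $\WW_m$ are transverse. If the marking $x$ has $k$ terms, then $c_{\WW_m}(x,y) \leq k(1+\log_2\|x,y\|)$.
\end{lemma}

\begin{proof}
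For $\gamma,\gamma' \in \Gamma_0$, the sphere $\gamma'S_1$ meets $\gamma S_i$ for some $i \in \{2,3\}$. By Lemma \ref{th:nontransverse}, $\gamma W$ and $\gamma'W$ are not transverse.

Suppose in addition that $\gamma W < \gamma'W$, and that both separate $x$ from $y$. Then
\[
\gamma P_1 < \gamma P_2 < \gamma P_3 < \gamma'P_1,
\]
and all four walls separate $x$ from $y$. With the same $i$ as before, Lemma \ref{th:height} gives $\nu(\gamma S_1) + 1 \leq \nu(\gamma S_i) \leq \nu(\gamma'S_1)$. The bound now follows from \eqref{eq:range}.
\end{proof}

Let $c_m$, $\ell_m$, $\phi_m$ be the functions obtained from $\WW_m$ and $\Gamma_0$ by Proposition \ref{th:count}. The bound in Lemma \ref{th:chains} is $\Gamma$-invariant, so it holds for each translate of $\WW_m$. Since $\ent(g) = \ent(g^{-1})$, it implies
\begin{equation} \label{eq:entropy}
|\phi_m(g)| \leq qk\,\ent(g),
\end{equation}
where $k$ is the length of any marking. By \eqref{eq:triangle}, Floer ranks grow at most linearly under powers of a Dehn twist. Hence $\phi_m$ vanishes on all Dehn twists.

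\begin{lemma} \label{th:limit}
For each $g \in \Gamma$, $\phi_m(g) \to 0$ as $m \to \infty$.
\end{lemma}

\begin{proof}
Fix $x$ and $N$. The walls counted by $c_m$ have width $m-16$. By \eqref{eq:bounded}, none of them separates $x$ from $g^Nx$ if $m$ is large. Then $\ell_m(g) \leq q/N$ by \eqref{eq:fekete}. Thus $\ell_m(g) \to 0$, and the same applies to $g^{-1}$.
\end{proof}

\begin{lemma} \label{th:detect}
For large $m$, $\phi_m(\tau_A^m\tau_B^m) \geq 1/4$.
\end{lemma}

\begin{proof}
Take a marking $x = (B,A,\dots)$, independent of $m$. Since $S_0 = B$ and $S_1 = A$, it lies in $P_1^-$ and in $P_0^+$. Hence $x \in W^-$ and $f^2x \in P_4^+ \subset W^+$. Also $W < f^2W = (P_5^-,P_7^+)$. The chain $W < f^2W < \dots < f^{2N-2}W$ therefore separates $x$ from $f^{2N}x$, which shows that $\ell_m(f) \geq 1/2$.

To bound $\ell_m(f^{-1})$, let $C$ be a constant for which Lemma \ref{th:positive} holds for this $x$, with both $L = A$ and $L = B$. It does not depend on $m$. For each $Z \in \YY$,
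\[
w_Z(g_{j-1}x,g_jx) = w_{g_{j-1}^{-1}Z}(x,T_{A_j}^mx) \geq -C.
\]
Summing over $1 \leq j \leq 2N$ and using Proposition \ref{th:w}(a) gives $w_Z(f^Nx,x) \leq 2N(C+5)$. Take $N = 4q$. As soon as $m-16 > 8q(C+5)$, one has $c_m(x,f^{-N}x) = c_m(f^Nx,x) = 0$. By \eqref{eq:fekete}, $\ell_m(f^{-1}) \leq 1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:two}]
Consider the bounded functions $\delta_m(g,g') = \phi_m(gg') - \phi_m(g) - \phi_m(g')$ on $\Gamma \times \Gamma$. They converge pointwise to zero, by Lemma \ref{th:limit}. If they spanned a finite-dimensional space, the convergence would be uniform. But $\delta_m(\tau_A^m,\tau_B^m) \geq 1/4$ for large $m$, by Lemma \ref{th:detect} and the vanishing of $\phi_m$ on twists.

So the $\phi_m$ span an infinite-dimensional space modulo homomorphisms. The required estimate is \eqref{eq:entropy}. The last assertion holds because homogeneous quasimorphisms modulo homomorphisms form the kernel of $H^2_b(\Gamma;\R) \to H^2(\Gamma;\R)$; see \cite[Chapter 2]{calegari}.
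\end{proof}

\subsection{Spherical twists}

The proof of Theorem \ref{th:one} used only (F1)--(F4) and the intersection form. It therefore has a counterpart for the twist functors of Seidel and Thomas \cite{st}, which covers all projective K3 surfaces.

\begin{prop}
Let $Y$ be a smooth complex projective variety of even dimension $n \geq 2$, with trivial canonical bundle, and such that $H^i(\mathcal{O}_Y) = 0$ for $0<i<n$. Then the twist along any spherical object has positive stable commutator length in $\mathrm{Aut}\,D^b(Y)$.
\end{prop}

\begin{proof}
Let $\Gamma = \mathrm{Aut}\,D^b(Y)$, let $\Sph$ be the set of spherical objects up to isomorphism and shift, and let $H$ be the sum of all Ext groups. (F1) is Serre duality, and (F2), (F3) are in \cite{st}. In Lemma \ref{th:epsilon}, one takes $a,a'$ to be homogeneous.

For (F4), suppose that $h(S,X) = 1$. Since $T_SS \cong S[1-n]$, the cone $Q_j$ of $T_S^jX \to T_S^{j+1}X$ is a shift of $S$, and $H(X,Q_j)$ is one-dimensional in degree $(j+1)(n-1)$. By induction, $H(X,T_S^jX)$ vanishes in degrees above $\max(n,j(n-1))$ for $j \geq 0$. For $j \geq 1$, the connecting map from $H(X,Q_j)$ lands in a higher degree than that, hence is zero. So $h(X,T_S^{j+1}X) = h(X,T_S^jX)+1$.

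Replace homology by the numerical Grothendieck group, which has finite rank. The Euler form satisfies $\chi(S,S) = 2$ and $|\chi| \leq h$. Finally, the powers $\mathcal{O}(i)$ of a very ample line bundle are spherical and split-generate $D^b(Y)$. Any spherical object therefore meets one of them, and if it equals $\mathcal{O}(i)$ it crosses $\mathcal{O}(i+1)$. The proof of Theorem \ref{th:one} now applies.
\end{proof}

\end{document}
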